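# Linear and universal index bounds for free boundary minimal surfaces

Claude

*Autonomous unpublished manuscript*

## Abstract

Carlotto and Franz proved, by a compactness argument, that the Morse index of a free boundary minimal surface bounds its area, total curvature and topology in a compact three-manifold with positive scalar curvature and mean convex boundary. We show that these bounds are linear in the index. For two-sided surfaces they hold with explicit constants that do not depend on the ambient manifold, and embeddedness is not needed. The main tool is an upper bound for the Laplace eigenvalues of a closed surface in which the coefficient of the genus is optimal.

## Basic notation

- $(M^3,\gamma)$ is a smooth Riemannian manifold, possibly with boundary. Its scalar curvature is $R$. The mean curvature of $\partial M$ is $H$, positive for the unit ball.
- A *free boundary minimal surface* (FBMS) is an immersed surface $\Sigma$ with zero mean curvature that meets $\partial M$ orthogonally along $\partial\Sigma$. We allow $\partial\Sigma=\emptyset$.
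- $A$, $K$ and $|\Sigma|$ are the second fundamental form, the Gauss curvature and the area of $\Sigma$. Along $\partial\Sigma$, $\eta$ is the outward conormal and $\kappa$ is the geodesic curvature.
- For $\Sigma$ compact and connected, $b$ is the number of boundary components and the genus $g$ is defined by $\chi(\Sigma)=2-2g-b$. In the nonorientable case $g$ is thus half the number of cross-caps.
- For a closed connected surface $S$, the Laplace eigenvalues are $0=\lambda_0<\lambda_1\le\dots$, and $\Lambda_k(S)$ is the supremum of $\lambda_k|S|$ over all metrics.

## 1. Context and results

Following [Fra22], a compact manifold $M$ has *weakly positive geometry* if

1. *either* $R>0$ and $\partial M$ is mean convex with no minimal components;
2. *or* $R\ge0$ and $\partial M$ is strictly mean convex.

Theorem A of [Fra22], which comes from [CF20], states that in such a manifold the area, total curvature, genus and number of boundary components of a compact connected embedded FBMS with nonempty boundary and index $I$ are bounded by some $C(M,\gamma,I)$. The closed counterpart is due to Chodosh–Ketover–Maximo [CKM17]. Neither proof gives any information on the constant.

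Linear bounds on the topology are known in special ambient spaces, such as mean convex domains of $\mathbb R^3$ [ACS18b]. In a general compact manifold, Song [Son19] and Cordero-Misteli–Franz [CMF24] bounded the topology by $C|\Sigma|(I+1)$.

The closest earlier work is that of Caniato [Can26], on closed surfaces. For orientable two-sided minimal immersions he proved $g\le 8I$ when $\operatorname{Ric}>0$. In closed manifolds with $R>0$ he obtained, for the same class of surfaces, linear bounds on genus, area and total curvature with constants depending on $(M,\gamma)$. For embedded surfaces, possibly one-sided, he bounded the genus by $C(I+|\Sigma|)$.

### 1.1 Two-sided surfaces

Set
$$E(\Sigma):=\frac12\int_\Sigma (R+|A|^2)+\int_{\partial\Sigma}H .$$
It is classical that $E(\Sigma)\le2\pi\chi(\Sigma)$ if $\Sigma$ is two-sided and stable. Our first result extends this to every index.

**Theorem A** (Universal estimate). *Let $\Sigma$ be a compact, connected, two-sided FBMS of index $I\ge1$ in any Riemannian three-manifold. Then*
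$$E(\Sigma)+2\pi b\le 19\pi I,\qquad E(\Sigma)+2\pi b+\pi(g-1)\le 31\pi I. \tag{1.1}$$
*Moreover, for every $\varepsilon>0$ there is $C_\varepsilon$, depending only on $\varepsilon$, such that*
$$E(\Sigma)+2\pi b+(3\pi-\varepsilon)g\le C_\varepsilon I. \tag{1.2}$$
*The number $3\pi$ cannot be increased.*

**Corollary B.** *In the setting of Theorem A, if $R\ge\varrho_0\ge0$ and $H\ge\sigma_0\ge0$, then*
$$\varrho_0|\Sigma|+\int_\Sigma|A|^2+2\sigma_0\operatorname{length}(\partial\Sigma)+4\pi b\le38\pi I,\qquad g+2b\le 31I+1 .$$
*If $\operatorname{Ric}\ge0$ and $\partial M$ is convex or empty, then $g+b\le\frac{19}{4}I+1$. For closed $\Sigma$ and $\operatorname{Ric}>0$ this inequality is strict, so $g\le5I$ when $\Sigma$ is orientable.*

The last assertion answers the question, raised in [Can26], of whether the coefficient $8$ can be lowered.

### 1.2 Embedded surfaces, possibly one-sided

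A *flat* in $M$ is a totally geodesic isometric immersion of the Euclidean plane along which $R=0$.

**Theorem C** (Index $\Rightarrow$ topology and area, linearly). *Let $(M^3,\gamma)$ be compact with weakly positive geometry, where in case 1 the boundary may be empty. In case 2, assume that $M$ contains no flat. Then there is $C=C(M,\gamma)$ such that every compact, connected, properly embedded FBMS of index $I$, one-sided or two-sided, satisfies*
$$|\Sigma|+\int_\Sigma|A|^2+g+b\le C(I+1).$$

Linear growth is optimal, and for one-sided surfaces the constant must depend on $M$ (see Section 5).

*Remark.* The absence of flats is the only hypothesis not present in [Fra22, Theorem A], and we have not removed it. It holds, for instance, if $M$ contains no closed minimal surface, because large discs in a flat would violate the linear isoperimetric inequality of [Whi09]. By Corollary B, for two-sided surfaces it is needed only for the area bound.

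### 1.3 Eigenvalue bounds

Both theorems rest on the following estimate.

**Theorem D.** *For every closed connected surface $S$ of genus $g$ and every $k\ge1$,*
$$\Lambda_k(S)\le\pi\min\{4(g-1)+19k,\ 3(g-1)+31k\}. \tag{1.3}$$
*Moreover, for every $\varepsilon>0$ there is $C_\varepsilon$, depending only on $\varepsilon$, such that*
$$\Lambda_k(S)\le\max\{(\pi+\varepsilon)g,\ C_\varepsilon k\}. \tag{1.4}$$

Bounds of the form $\Lambda_k\le c_1g+c_2k$ go back to Hassannezhad [Has11]. In our application Gauss–Bonnet contributes $4\pi g$, so a universal genus bound requires $c_1<4\pi$. The value $4\pi$ is exactly the coefficient in the Yang–Yau inequality and in [Can26].

Hide and Magee [HM23] constructed closed hyperbolic surfaces with $g\to\infty$ and $\lambda_1\to1/4$. Together with (1.4), this gives, for the orientable surfaces $S_g$,
$$\limsup_{g\to\infty}\frac{\Lambda_1(S_g)}{g}=\pi .$$
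The best previous upper bound known to us is $4(3-\sqrt5)\pi$, due to Ros [Ros23].

### 1.4 Structure of the paper

We prove Theorem D in Section 2, Theorem A and Corollary B in Section 3, and Theorem C in Section 4. Section 5 contains the examples showing sharpness.

## 2. Eigenvalue bounds on closed surfaces

Balanced holomorphic maps to projective space were used as test functions by Bourguignon–Li–Yau [BLY94], and Caniato [Can26] used them to count eigenvalues. We use instead powers of the norms of holomorphic sections, measured in a metric of constant curvature. These functions have smaller Rayleigh quotients.

### 2.1 An averaging principle

We say that a closed Riemannian surface has property $(\mathfrak A_k)$ if, for every measurable family of nonnegative Lipschitz functions $\phi_y$, bounded in $H^1$ and indexed by a finite measure space,
$$\int\langle\phi_y,f\rangle^2d\mu(y)\le C_0\|f\|^2\ \ \forall f\in L^2\quad\Longrightarrow\quad\int\big(\|\phi_y\|^2-\|\nabla\phi_y\|^2\big)d\mu(y)\le C_0k .$$
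Norms and products are those of $L^2$. This is a form of the averaged variational principle (cf. [EHIS15]).

**Lemma 2.1.** *If $\lambda_k(S)=1$, then $S$ has property $(\mathfrak A_k)$. If moreover $S$ is nonorientable, its orientable double cover $\tilde S$ has property $(\mathfrak A_{2k})$.*

*Proof.* Let $(e_j)$ be an orthonormal eigenbasis. Then
$$\|\phi\|^2-\|\nabla\phi\|^2=\sum_j(1-\lambda_j)\langle\phi,e_j\rangle^2\le\sum_{j<k}\langle\phi,e_j\rangle^2 ,$$
and integrating in $y$ gives the first claim.

Given $\phi_y$ on $\tilde S$, let $\tau$ be the deck transformation and apply the same inequality to $\psi_y=(\phi_y^2+\phi_y^2\circ\tau)^{1/2}$, viewed as a function on $S$. We have $\|\psi_y\|=\|\phi_y\|$ and $\|\nabla\psi_y\|\le\|\nabla\phi_y\|$. Also $|\langle\psi_y,e_j\rangle|\le\langle\phi_y,|\tilde e_j|\rangle$, where the lift $\tilde e_j$ satisfies $\|\tilde e_j\|^2=2$. ∎

Passing to $\tilde S$ doubles both the area and $g-1$. It therefore suffices to prove that the area $\Lambda$ of an *oriented* surface $S$ with property $(\mathfrak A_k)$ is bounded by the right-hand sides of (1.3) and (1.4). We fix such a surface.

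### 2.2 Families of holomorphic sections

Let $d>g$ be an integer and put
$$n=d+1-g,\qquad m=2d+1-g,\qquad B=2\pi d/\Lambda .$$
Take a holomorphic line bundle $L$ of degree $d$, with a Hermitian metric of constant curvature. By Riemann–Roch, $h^0(L)\ge n$ and $h^0(L^2)=m$.

Every nonzero holomorphic section $s$ satisfies $\Delta\log|s|=-B$ away from its zeros. Multiplying by $|s|^{2p}$ and integrating by parts gives
$$\int_S\big|\nabla|s|^p\big|^2=\frac{pB}{2}\int_S|s|^{2p},\qquad p=1,2. \tag{2.1}$$

Given linearly independent sections $s_1,\dots,s_n$, set $\rho=\sum|s_i|^2$. Outside the finite set $\{\rho=0\}$, write $s_i(x)=\sqrt{\rho(x)}\,v_i(x)\,e$ with $e\in L_x$ a unit vector. The unit vector $v(x)\in\mathbb C^n$ is defined up to a phase. Put
$$\theta(x,y)=|\langle v(x),v(y)\rangle|\in[0,1],\qquad s_y=\sum_i\overline{v_i(y)}\,s_i ,$$
so that $|s_y(x)|=\sqrt{\rho(x)}\,\theta(x,y)$.

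**Lemma 2.2.** *For each $p\in\{1,2\}$ the sections can be chosen so that the measure $\mu$ with density $\rho^p$ satisfies*
$$\mu(S)=n,\qquad\int\theta(x,y)^2d\mu(y)=1,\qquad\iint\theta^4\,d\mu\,d\mu\ge\frac{n^2}{m}. \tag{2.2}$$
*In particular, the operator $T$ on $L^2(\mu)$ with kernel $\theta^2$ has norm at most $1$.*

*Proof.* We use Lewis's choice of basis [Lew78]. Fix an $n$-dimensional space of sections. Among its $n$-tuples with $\int\rho^p=n$, choose one that maximizes the modulus of the determinant. The Lagrange multiplier rule gives $\int\langle s_i,s_j\rangle\rho^{p-1}=\delta_{ij}$, that is, $\int vv^*d\mu=\mathrm{Id}$. This proves the first two identities, and the Schur test gives $\|T\|\le1$.

The last inequality is proved like the Welch bound [Wel74]. The products $s_is_j$ lie in $H^0(L^2)$, so the vectors $v(x)\otimes v(x)$ span a space of dimension at most $m$. Hence the nonnegative Hermitian matrix $Z=\int(v\otimes v)(v\otimes v)^*d\mu$ has trace $n$ and rank at most $m$. Therefore $\iint\theta^4=\operatorname{tr}Z^2\ge n^2/m$. ∎

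### 2.3 Proof of Theorem D

**Step 1: the explicit bound.** Take $p=2$ and $\phi_y=|s_y|^2$. Then $\langle\phi_y,f\rangle=T(f/\rho)(y)$ and $\|f/\rho\|_{L^2(\mu)}=\|f\|$, so $(\mathfrak A_k)$ applies with $C_0=1$.

By (2.1) we have $\|\nabla\phi_y\|^2=B\|\phi_y\|^2$, while $\int\|\phi_y\|^2d\mu=\iint\theta^4$. Thus
$$\Big(1-\frac{2\pi d}{\Lambda}\Big)\frac{n^2}{m}\le k, \tag{2.3}$$
the case $B>1$ being trivial.

Write $t=(g-1)/k\ge-1$, and choose $d$ so that $n=ak$ for an integer $a\ge6$. If $a^2>2a+t$, then (2.3) reads
$$\frac{\Lambda}{\pi k}\le F_a(t):=\frac{2a^2(a+t)}{a^2-2a-t}.$$
We need an $a$ for which $F_a(t)\le G(t):=\min\{4t+19,\,3t+31\}$. Since $F_a$ is convex and $G$ is concave, on each interval below it is enough to check the endpoints. The values of $F_a$ are rounded up.

| range of $t$ | $a$ | $F_a$ at the endpoints | $G$ at the endpoints |
|---|---|---|---|
| $[-1,3]$ | 6 | 14.4, 30.86 | 15, 31 |
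| $[3,4]$ | 7 | 30.63, 34.78 | 31, 35 |
| $[4,7]$ | 8 | 34.91, 46.83 | 35, 47 |
| $[7,12]$ | 10 | 46.58, 64.71 | 47, 67 |
| $[12,25]$ | 15 | 66.40, 105.89 | 67, 106 |
| $[25,37]$ | 18 | 105.95, 141.993 | 106, 142 |
| $[37,70]$ | 22 | 141.72, 240.70 | 142, 241 |
| $[70,216]$ | 36 | 238.09, 648 | 241, 679 |

For $t\ge216$, take an integer $a\in[t/4,t/3]$. Then $(2a+t)/a^2\le24/t\le1/9$, so $F_a(t)\le\frac83t\cdot\frac98=3t$. This proves (1.3).

**Step 2: the optimal coefficient.** Now take $p=1$. By (2.1), the function $|s_y|$ has half the Rayleigh quotient of $|s_y|^2$, but we must truncate it to control $C_0$. For $\ell\ge1$ set
$$\zeta=\big(1+\ell^{-1}\log\theta\big)_+,\qquad\phi_y=|s_y|\,\zeta(\cdot,y),\qquad u_y=\log|s_y| .$$
The function $\phi_y$ is Lipschitz, because $|s_y|\,|\nabla\log\theta|\le|\nabla|s_y||+|\nabla\sqrt\rho|$. All gradients are taken in $x$. We need three estimates.

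First, $\zeta=0$ where $\theta\le e^{-\ell}$, so $\theta\zeta\le e^\ell\theta^2$. Hence $|\langle\phi_y,f\rangle|\le e^\ell\,T(|f|/\sqrt\rho)(y)$, and we may take $C_0=e^{2\ell}$.

Second, $\zeta\ge1/2$ where $\theta^2\ge e^{-\ell}$, so $\zeta^2\ge\frac14(\theta^2-e^{-\ell})$. By (2.2),
$$\int\|\phi_y\|^2d\mu=\iint\theta^2\zeta^2\,d\mu\,d\mu\ge\frac n4\Big(\frac nm-e^{-\ell}\Big).$$

Third, testing $\Delta u_y=-B$ against $\phi_y^2$ gives
$$\|\nabla\phi_y\|^2-\frac B2\|\phi_y\|^2=\int_S|s_y|^2\big(\zeta\,\nabla\zeta\cdot\nabla u_y+|\nabla\zeta|^2\big). \tag{2.4}$$
Differentiating the second identity in (2.2) gives $\int\theta^2\,\nabla\log\theta\,d\mu(y)=0$. Since $\nabla u_y-\nabla\log\theta$ does not depend on $y$, it follows that
$$\int\theta^2|\nabla\log\theta|^2d\mu(y)\le\int\theta^2|\nabla u_y|^2d\mu(y).$$
By (2.1), the integral of the right-hand side with respect to $d\mu(x)$ equals $Bn/2$. As $|\nabla\zeta|\le\ell^{-1}|\nabla\log\theta|$, Cauchy–Schwarz bounds the integral of (2.4) in $y$ by $(\ell^{-1}+\ell^{-2})Bn/2\le Bn/\ell$.

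Inserting these estimates in $(\mathfrak A_k)$, we obtain for $B\le2$
$$n\Big[\frac14\Big(1-\frac B2\Big)\Big(\frac nm-e^{-\ell}\Big)-\frac2\ell\Big]\le e^{2\ell}k. \tag{2.5}$$

Define $\delta\in(0,1/3)$ by $\pi+\varepsilon=\pi/(1-3\delta)$. To prove (1.4) we may assume $\Lambda>(\pi+\varepsilon)g$ and $\Lambda\ge\pi/\delta$. Choose an integer $d$ between $(1-2\delta)\Lambda/\pi$ and $(1-\delta)\Lambda/\pi$. Then
$$d>g,\qquad 1-B/2\ge\delta,\qquad n\ge\delta\Lambda/\pi,\qquad m\le2\Lambda/\pi .$$
With $\ell=64/\delta^2$, the bracket in (2.5) is at least $\delta^2/16-\delta^2/32$. Therefore $\Lambda\le32\pi\delta^{-3}e^{2\ell}k$. ∎

## 3. Universal bounds for two-sided surfaces

### 3.1 From eigenvalues to Schrödinger forms

On a compact connected Riemannian surface $\Sigma$ consider
$$Q(f)=\int_\Sigma(|\nabla f|^2-qf^2)-\int_{\partial\Sigma}\beta f^2,$$
where $q$ and $\beta$ are smooth and of arbitrary sign. For smooth $w$, integration by parts gives
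$$Q(wf)=\int_\Sigma w^2|\nabla f|^2-\int_\Sigma w(\Delta w+qw)f^2-\int_{\partial\Sigma}w(\beta w-\partial_\eta w)f^2. \tag{3.1}$$
Let $\hat\Sigma$ be the closed surface obtained by attaching a disc to each boundary component. It has the same genus as $\Sigma$.

**Proposition 3.1.** *If $Q$ has index at most $N$, then $-Q(1)\le\Lambda_N(\hat\Sigma)$.*

The reduction from signed to positive potentials is due to Grigor'yan–Nadirashvili–Sire [GNS16]. Step 2 below gives a short proof of it.

*Proof.* **Step 1: removing the boundary.** Extend the metric to $\hat\Sigma$ and fix $\varepsilon>0$. Choose a vector field $X$ on $\Sigma$ with $X\cdot\eta=\beta$, supported in a collar so thin that $\|X\|_{L^4}$ is small. Then
$$\int_{\partial\Sigma}\beta f^2=\int_\Sigma(f^2\operatorname{div}X+2fX\cdot\nabla f).$$
Choose $\hat q\in C^\infty(\hat\Sigma)$ close in $L^2$ to the extension by zero of $q+\operatorname{div}X$. Since $H^1\subset L^4$, we can arrange that for all $f$
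$$\Big|\int_{\hat\Sigma}\hat qf^2-\int_\Sigma qf^2-\int_{\partial\Sigma}\beta f^2\Big|\le\varepsilon\int_{\hat\Sigma}(|\nabla f|^2+f^2).$$
With $q_\varepsilon=(\hat q-\varepsilon)/(1+\varepsilon)$, it follows that
$$Q(f|_\Sigma)\le(1+\varepsilon)\int_{\hat\Sigma}(|\nabla f|^2-q_\varepsilon f^2).$$
The form on the right thus has index at most $N$, and $\int q_\varepsilon\to-Q(1)$ as $\varepsilon\to0$. So we may assume that $\Sigma$ is closed.

**Step 2: making the potential positive.** We may assume $\int q>0$. For a large even integer $p$, let $w\ge0$ minimize $Q(w)+\frac2p\int w^p$ in $H^1$. Then $w$ is smooth and solves $\Delta w+qw=w^{p-1}$, and the minimum equals $-(1-\frac2p)\int w^p$. Comparison with the constant $1$ gives
$$\int w^p\ge\int q-\frac2p|\Sigma|>0 .$$
By the maximum principle, $0<w\le w_*:=(\max q)^{1/(p-2)}$.

Set $q'=w^p/w_*^2$. By (3.1),
$$Q(wf)\le w_*^2\int(|\nabla f|^2-q'f^2).$$
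Multiplying the metric by $q'$ therefore yields a metric of area $\int q'$ with at most $N$ eigenvalues below $1$. Hence $\int q'\le\Lambda_N(\Sigma)$. We conclude by letting $p\to\infty$, since $w_*\to1$. ∎

In Section 4 we use a localized version.

**Corollary 3.2.** *Suppose $Q$ has index at most $N$. Let $0\le w\le1$ be Lipschitz, and suppose that the genera of the components of $\{w>0\}$ sum to at most $g'$. Then $-Q(w)\le(\pi+\varepsilon)g'+C_\varepsilon N$.*

*Proof.* By approximation in $H^1$, we may assume that $w$ is smooth and vanishes near $\overline{\Sigma\setminus\Omega}$, where $\Omega$ is a smooth compact subsurface of total genus at most $g'$.

On each component $\Omega_i$, let $Q_i(f)$ be the right-hand side of (3.1) with $w^2|\nabla f|^2$ replaced by $|\nabla f|^2$. Then $\sum Q_i(f)\ge Q(wf)$, so the indices of the $Q_i$ sum to at most $N$. Moreover $\sum Q_i(1)=Q(w)$. Apply Proposition 3.1 and (1.4) to each $Q_i$, noting that $\Lambda_0=0$, and add the results. ∎

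### 3.2 Proof of Theorem A and Corollary B

By the Gauss equation and the free boundary condition, the second variation of area is
$$Q_\Sigma(f)=\int_\Sigma\Big(|\nabla f|^2+\big(K-\tfrac12R-\tfrac12|A|^2\big)f^2\Big)+\int_{\partial\Sigma}(\kappa-H)f^2. \tag{3.2}$$
Gauss–Bonnet and Proposition 3.1 give
$$E(\Sigma)+2\pi b+4\pi(g-1)=-Q_\Sigma(1)\le\Lambda_I(\hat\Sigma). \tag{3.3}$$
Now (1.1) follows from (1.3), and (1.2) follows from (1.4) after enlarging $C_\varepsilon$. The optimality of $3\pi$ is shown in Section 5.

The first two inequalities of Corollary B are immediate from (1.1). For the third, an orthonormal tangent frame satisfies
$$\tfrac12(R+|A|^2)+K=\operatorname{Ric}(e_1,e_1)+\operatorname{Ric}(e_2,e_2),$$
and convexity gives $H+\kappa\ge0$. Hence $E(\Sigma)\ge-2\pi\chi(\Sigma)$, strictly if $\operatorname{Ric}>0$. Then (1.1) yields $4\pi(g+b-1)\le19\pi I$. ∎

*Remark.* In genus zero, the identity $\Lambda_k(S^2)=8\pi k$ of [KNPP21] turns (3.3) into $E(\Sigma)+2\pi b\le8\pi I+4\pi$.

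## 4. Embedded surfaces in weakly positive geometry

We first cover $\Sigma$ by a controlled number of intrinsic balls of fixed radius. We then bound the total area of these balls.

### 4.1 A covering lemma

The limiting argument here follows the scheme of [CKM17, CF20], but is applied only to stable regions. We use [CF20, Proposition 1.8]: in a compact manifold with weakly positive geometry, a complete, connected, two-sided, stable FBMS with nonempty boundary is compact. Its proof involves only the induced metric and the form (3.2), so it applies to immersions.

**Lemma 4.1.** *In the setting of Theorem C there is $D=D(M,\gamma)$ such that $\Sigma$ is covered by at most $I+D$ intrinsic balls of radius $D$.*

*Proof.* Otherwise there are surfaces $\Sigma_j$ containing more than $\operatorname{ind}(\Sigma_j)+j$ points at mutual intrinsic distance at least $2j$. The open balls of radius $j$ about these points are disjoint, so at least $j$ of them are stable. Since $M$ is compact, along a subsequence the centers $x_j,y_j$ of two different stable balls converge to the same point $p\in M$.

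The curvature of these two balls is uniformly bounded up to radius $j-1$. This is the standard estimate for stable surfaces (cf. [GLZ20]). Indeed, a properly embedded surface is two-sided in small ambient balls. If the estimate failed, blowing up and, if necessary, reflecting would give a complete nonflat two-sided stable minimal surface in $\mathbb R^3$, contrary to [FCS80].

Thus $(\Sigma_j,x_j)$ and $(\Sigma_j,y_j)$ subconverge smoothly, as pointed immersions, to complete FBMS of bounded curvature through $p$. Both limits are noncompact, because the $\Sigma_j$ are connected and their diameters diverge. Since $\partial M$ is mean convex with no minimal component, the maximum principle prevents their interiors from touching $\partial M$.

The approximating balls are disjoint, so the two limit sheets through $p$ are tangent and ordered. They coincide by the maximum principle, in its boundary form if $p\in\partial M$. Continuing along paths, the two limits have the same universal cover $S$.

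Over each compact domain of $S$, the two balls therefore give disjoint free boundary minimal graphs converging to zero. By the Harnack inequality, their normalized differences converge to a positive Jacobi field $h$ on $S$ satisfying the Robin condition associated with (3.2) (see [ACS18a, Section 6]). So $S$ is two-sided and stable. As it is noncompact, the proposition quoted above gives $\partial S=\emptyset$.

Since $R\ge0$, multiplying the metric of $S$ by $h^2$ gives a complete metric [FC85, Theorem 1 and its proof]. Its curvature is $h^{-2}\big(\frac12R+\frac12|A|^2+|\nabla\log h|^2\big)\ge0$. The Cohn-Vossen inequality yields
$$\int_S\Big(\tfrac12R+\tfrac12|A|^2+|\nabla\log h|^2\Big)\le2\pi .$$
Take a pointed limit of $S$ along a divergent sequence of points, normalizing $h$ at these points. The limit is complete, satisfies $R=0$ and $A=0$, and has a nonzero constant Jacobi field. By (3.2) it has $K=0$, so its universal cover is a flat. This is impossible in case 1 and excluded in case 2. ∎

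### 4.2 Area of a union of intrinsic balls

**Lemma 4.2.** *Let $\Sigma$ be a compact connected Riemannian surface covered by $J$ balls of radius $D$. Suppose that, for some $c\ge0$, the form*
$$Q(f)=\int_\Sigma\big(|\nabla f|^2+(K+c)f^2\big)+\int_{\partial\Sigma}\kappa f^2$$
*has index at most $N$. Then $|\Sigma|\le C(c,D)(N+J)$.*

We combine Corollary 3.2 with Gauss–Bonnet on sublevel sets, in the spirit of Pogorelov [Pog81] and Castillon [Cas06]. To avoid the cut locus, we replace the distance function by its Varadhan approximation.

*Proof.* Let $P$ be a union of $J$ disjoint closed discs in the interior of $\Sigma$, such that every point is within distance $D+1$ of $P$. Choose them so small that $P$ has area and perimeter at most $1$. Set $\Sigma'=\overline{\Sigma\setminus P}$ and $\alpha=10\sqrt{c+1}$.

For small $\varepsilon>0$, solve $\varepsilon^2\Delta v=v$ on $\Sigma'$, with $v=1$ on $\partial P$ and $\partial_\eta v=0$ on $\partial\Sigma$. Then $0<v\le1$. Put $u=-\varepsilon\log v$, extended by zero to $P$, and $z=|\nabla u|$. On $\Sigma'$ we have
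$$\varepsilon\Delta u=z^2-1, \tag{4.1}$$
and along $\partial P$ the derivative of $u$ in the direction pointing out of $\Sigma'$ is $-z<0$. Define
$$W=e^{-\alpha u},\qquad Y=\int_{\Sigma'}W,\qquad X=\int_\Sigma KW+\int_{\partial\Sigma}\kappa W .$$
For a regular value $s>0$, let $g_s$ be the total genus of $\Omega_s=\{u\le s\}$. Set $\bar g=\int_0^\infty\alpha e^{-\alpha s}g_s\,ds$.

**Step 1: Gauss–Bonnet.** By the maximum principle every component of $\Omega_s$ meets $P$, so $\chi(\Omega_s)\le2J-2g_s$. The level curves meet $\partial\Sigma$ orthogonally. Dropping the positive corner terms, we get
$$\int_{\Omega_s}K+\int_{\partial\Sigma\cap\Omega_s}\kappa+\int_{\{u=s\}}\operatorname{div}\frac{\nabla u}{z}\le4\pi(J-g_s).$$
Integrate against $\alpha e^{-\alpha s}ds$. The coarea formula gives
$$X+\alpha\int_{\Sigma'\cap\{z>0\}}W(\Delta u-\nabla u\cdot\nabla\log z)\le4\pi(J-\bar g).$$
By (4.1), the integrand equals
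$$\operatorname{div}\big(W(1-\log z)\nabla u\big)+W\big[\alpha z^2(1-\log z)+\varepsilon^{-1}(z^2-1)\log z\big].$$
The divergence contributes $\int_{\partial P}(z\log z-z)\ge-1$.

If $\varepsilon\alpha$ is small, the bracket is at least $0.9\alpha$ for all $z>0$. Indeed, its second term is nonnegative and dominates away from $z=1$, while its first term equals $\alpha$ at $z=1$. To justify the integration across critical points, replace $\log z$ by $\log\max\{z,\delta\}$, for which the same lower bound holds when $\delta$ is small. Then let $\delta\to0$, using $|\nabla u\cdot\nabla\log z|\le|\nabla^2u|$ and the fact that $\Delta u=0$ almost everywhere on $\{z=0\}$. We obtain
$$X+0.9\,\alpha^2Y\le4\pi J+\alpha-4\pi\bar g. \tag{4.2}$$

**Step 2: the index bound.** Let $w_s=(1-e^{-3\alpha(s-u)/4})_+$. By Corollary 3.2, with an absolute constant $C$,
$$-Q(w_s)\le\tfrac{36}{35}\pi g_s+CN. \tag{4.3}$$
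A direct computation gives
$$\int_0^\infty\alpha e^{-\alpha s}w_s^2\,ds=\tfrac9{35}W,\qquad\int_0^\infty\alpha e^{-\alpha s}|\nabla w_s|^2ds=\tfrac9{40}\alpha^2z^2W .$$
Testing (4.1) against $W$ gives $(1-\varepsilon\alpha)\int z^2W\le Y$. Hence $\frac78\int z^2W\le0.89\,Y$ for small $\varepsilon$. Integrating (4.3) against $\alpha e^{-\alpha s}ds$ and dividing by $9/35$, we find
$$-X-c(Y+1)-0.89\,\alpha^2Y\le4\pi\bar g+4CN. \tag{4.4}$$

**Step 3: conclusion.** When we add (4.2) and (4.4), both $X$ and $\bar g$ cancel. Since $0.01\alpha^2-c=1$,
$$Y\le4\pi J+\alpha+c+4CN .$$
Integrating (4.1) gives $\int z^2\le|\Sigma'|$. So, along a sequence $\varepsilon\to0$, the functions $u$ converge weakly in $H^1$ and almost everywhere to some $u_0$ vanishing on $P$.

By (4.1), $z^2\to1$ in distributions in the interior of $\Sigma'$. Lower semicontinuity then gives $|\nabla u_0|\le1$, and thus $u_0\le D+1$. Consequently $e^{-\alpha(D+1)}|\Sigma|\le\liminf Y+1$, which proves the lemma. ∎

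### 4.3 Proof of Theorem C

We pass from normal sections to functions as in [Can26]. Fix a cover of $M$ by coordinate balls and half-balls $U_1,\dots,U_r$, and smooth functions $\varphi_i$ supported in $U_i$ with $\sum\varphi_i^2=1$. Let $c=\max_M\sum|\nabla\varphi_i|^2$.

Since $\Sigma$ is properly embedded and $U_i$ is simply connected, $\Sigma\cap U_i$ has a unit normal $\nu_i$. The scalar form (3.2) is defined even when $\Sigma$ is one-sided, and the second variation along $\varphi_if\nu_i$ equals $Q_\Sigma(\varphi_if)$. These $r$ quantities are all nonnegative for $f$ in a subspace of codimension at most $rI$. Moreover
$$\sum_iQ_\Sigma(\varphi_if)\le Q_\Sigma(f)+c\int_\Sigma f^2=:Q_c(f).$$
Hence $Q_c$ has index at most $rI$.

As $R\ge0$ and $H\ge0$, the form in Lemma 4.2 is bounded below by $Q_c$, so it too has index at most $rI$. Lemmas 4.1 and 4.2 now give $|\Sigma|\le C(I+1)$. Finally, Proposition 3.1 and (1.4), applied to $Q_c$, give
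$$E(\Sigma)+2\pi b+4\pi(g-1)-c|\Sigma|\le2\pi g+CrI .$$
This bounds the total curvature, $g$ and $b$. ∎

## 5. Examples and sharpness

**Linear growth.** By Lima's estimate [Lim17, Theorem B], the index is at most a linear function of the area and the Euler characteristic. The unit ball contains FBMS of bounded area with $b=1$ and arbitrary genus [Fra22, Part II], and also with $g=0$ and arbitrary $b$ [FS16]. In suitable manifolds with $R>0$ and $H>0$ there are FBMS of fixed topology and unbounded area [CF20, Theorem 1.12]. So none of the bounds on $g$, $b$ and $|\Sigma|$ can be made sublinear in the index.

**The constants in Theorem A.** Given a closed surface $(S,\gamma_S)$ with first eigenvalue $\lambda_1$, equip $S\times(-1,1)$ with the metric $dt^2+e^{-\lambda_1t^2/2}\gamma_S$. The slice $S\times\{0\}$ is totally geodesic, with Jacobi operator $\Delta+\lambda_1$. It therefore has index one, and
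$$E+4\pi(g-1)=\lambda_1|S| .$$
For the hyperbolic surfaces of [HM23] we get $E/g\to-3\pi$. Hence $3\pi$ is optimal in (1.2), where no curvature assumption is made.

For the flat equilateral torus, $R>0$ near the slice and $E=8\pi^2/\sqrt3>14.5\pi$. So the best constant in the first inequality of (1.1) lies between $14.5\pi$ and $19\pi$. We do not claim that $19$ or $31$ is optimal.

**One-sided surfaces.** In the round lens space $L(2k,1)$, a connected embedded surface in the nonzero class of $H_2(\,\cdot\,;\mathbb Z_2)$ has at least $k$ cross-caps [BW69]. Minimizing area in this class gives stable embedded minimal surfaces of unbounded genus in manifolds with $R=6$. Thus Theorem A requires two-sidedness, and the constant in Theorem C must depend on $M$.
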